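\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bT}{\mathbb T}
\newcommand{\bG}{\mathbb G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title{On Siu's theorem and calibrated cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complex manifold, the upper level sets of the density of a closed positive current are analytic, and the rectifiable part of the current is closed. We show that both statements fail in special Lagrangian geometry of dimension at least $3$ and in associative, coassociative and Cayley geometry. If $L$ is any compact calibrated submanifold of a closed manifold of one of these types, then every nonnegative upper semicontinuous function on $L$ is the density of a positive cycle. On flat tori, a positive cycle can have a nonzero rectifiable part and give no mass to any calibrated submanifold. We also find the sharp exponent for the decay of mass around $L$ that forces the restriction of a positive cycle to $L$ to be closed.
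\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed positive current on a complex manifold has a density at every point, its Lelong number. By Siu's theorem \cite{Siu}, the points where the density is at least $c>0$ form an analytic subvariety. The current is therefore a countable combination of subvarieties plus a diffuse remainder, and each piece is closed by itself.

Harvey and Lawson \cite{HL1} extended the notion of positivity to any calibration, and later developed the corresponding potential theory \cite{HL2,HL3}. Recall that a \emph{calibration} on a Riemannian manifold $M$ is a closed $k$-form $\phi$ with $\phi(\eta)\le1$ for all unit simple $k$-vectors $\eta$. The planes with $\phi(\eta)=1$ are said to be calibrated. A $k$-current $T$ of locally finite mass is \emph{positive} if its polar vector lies almost everywhere in the convex cone generated by the calibrated planes. It is a \emph{positive cycle} if moreover $\partial T=0$. Its mass measure is $\|T\|(f)=T(f\phi)$. Positive cycles minimize mass in their real homology classes, and for a constant $C$ depending only on the local geometry of $M$,
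\begin{equation}\label{mono}
s\longmapsto e^{Cs}s^{-k}\|T\|(B_s(p))\quad\text{is nondecreasing for small }s .
\end{equation}
Hence the density $\Theta(T,p)=\lim_{s\to0}\|T\|(B_s(p))/(\omega_ks^k)$ exists, where $\omega_k$ is the volume of the unit $k$-ball, and it is upper semicontinuous. The sets
\[
E_c(T)=\{p:\Theta(T,p)\ge c\},\qquad c>0,
\]
are closed and have locally finite $\cH^k$ measure. The restriction of $T$ to their union is rectifiable by Allard's theorem \cite{All}. We call it the \emph{rectifiable part} of $T$.

The problem of extending Siu's theorem to a calibrated geometry consists of the following questions.
\begin{itemize}
\item[(Q1)] Is the rectifiable part of a positive cycle closed?
\item[(Q2)] Is $E_c(T)$ covered, up to an $\cH^k$-null set, by countably many calibrated submanifolds?
\item[(Q3)] If $L$ is a compact calibrated submanifold, is $\mathbf 1_LT$ closed?
\end{itemize}
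Submanifolds are always embedded and without boundary. For the powers of a K\"ahler form all three answers are positive. The third one is a case of the extension theorem of Skoda and El Mir \cite{Sk,EM}.

We answer the three questions for the other four principal geometries of \cite{HL1}, where to our knowledge none of them had been decided. Let $q=\dim M-k$ and put
\begin{equation}\label{gamma}
m=\max\{2,\min\{k,q\}\},\qquad \gamma_0=\frac{m-2}{m-1}.
\end{equation}
We say that $(M,\phi)$ is \emph{special} if $M$ has a torsion-free $G$-structure and $\phi$ is the parallel calibration in one of the following rows.
\[
\begin{array}{l|c|c|c|c}
 & G & k & q & \gamma_0\\ \hline
\text{special Lagrangian, } n\ge3 & SU(n) & n & n & (n-2)/(n-1)\\
\text{associative} & G_2 & 3 & 4 & 1/2\\
\text{coassociative} & G_2 & 4 & 3 & 1/2\\
\text{Cayley} & Spin(7) & 4 & 4 & 2/3
\end{array}
\]
Our main result says that in these geometries upper semicontinuity is the only restriction on the density along a calibrated submanifold.

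\begin{theorem}\label{TA}
Let $(M,\phi)$ be closed and special, let $L\subset M$ be a compact calibrated submanifold, and let $\theta:L\to[0,\infty)$ be upper semicontinuous. Then there is a positive cycle
\[
T=\theta[L]+R,
\]
where $R$ has integrable coefficients, such that $\Theta(T,\cdot)=\theta$ at every point of $L$ and $\Theta(T,\cdot)=0$ outside $L$.
\end{theorem}

Thus every closed subset of $L$ is a set $E_1(T)$. Taking for $\theta$ the indicator function of a small closed ball, we get a positive cycle whose rectifiable part is that ball with multiplicity one. So (Q1) and (Q3) have a negative answer, even when the density takes only integer values. The answer to (Q2) is also negative.

\begin{theorem}\label{TB}
For each special geometry there is a positive cycle $T$ on the flat torus $\R^{k+q}/\mathbb Z^{k+q}$ such that $\cH^k(E_1(T))>0$ and $\|T\|(Z)=0$ for every $k$-dimensional real analytic submanifold $Z$. In particular $E_1(T)$ meets every calibrated submanifold in an $\cH^k$-null set.
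\end{theorem}

The theorem of Skoda and El Mir does survive if the mass of $T$ decays fast enough around $L$, and we determine the exponent.

\begin{theorem}\label{TC}
Let $\phi$ be a parallel calibration on a closed Riemannian manifold $M$, let $L$ be a compact calibrated submanifold, and let $r=\dist(\cdot,L)$.
\begin{itemize}
\item[(i)] If a positive cycle $T$ satisfies
\begin{equation}\label{decay}
\liminf_{h\to0}\,h^{-\gamma_0}\,\|T\|(\{0<r<h\})=0,
\end{equation}
then $\mathbf 1_LT$ is a locally constant multiple of $[L]$.
\item[(ii)] Suppose that $(M,\phi)$ is special and $0<\gamma<\gamma_0$. For every smooth $\theta\ge0$ on $L$ there is a positive cycle $T$, smooth outside $L$, with
\[
\mathbf 1_LT=\theta[L],\qquad \|T\|(\{0<r<h\})=O(h^\gamma).
\]
\end{itemize}
\end{theorem}

When $k\le2$ or $q\le2$ we have $\gamma_0=0$ and \eqref{decay} always holds. Special Lagrangian threefolds are therefore the first case in which (Q3) can fail. We do not decide whether the bound $O(h^{\gamma_0})$ would be enough in (i).

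The idea of the construction is the following. The boundary of $\theta[L]$ can be cancelled by a field of Biot--Savart type, of size $r^{1-q}$. This field is not positive. However, it can be chosen tangent to the set of calibrated planes at the tangent plane of $L$. It is then dominated like the off-diagonal entry of a $2\times2$ matrix. One diagonal entry is a cloud of planes parallel to $L$, of density $r^{\gamma-q}$. The other is a strictly positive \emph{closed} current of size $r^{2-\gamma-q}$. In complex geometry the second current does not exist for any $\gamma>0$, because $\log r$ is plurisubharmonic in the flat model. We show that in the special geometries it exists for all $\gamma<\gamma_0$.

The number $\gamma_0$ is the exponent for which Stein and Weiss \cite{SW} proved that a power of the length of a harmonic gradient in $\R^m$ is subharmonic. The failure of the logarithm to be subharmonic when $m\ge3$ is also behind Wolff's counterexamples on boundary values of harmonic gradients \cite{Wo}. The inequality between angles used for Theorem \ref{TC}(i) is a weak form of the angle criterion of Lawlor and Nance \cite{La,Na}.

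Previous work on extending Siu's theorem stays close to complex geometry. For positive pluriharmonic currents see Dinh, Nguyen and Nguyen \cite{DNN}. For almost complex manifolds, which we do not treat, the question was posed by Elkhadhra \cite[Problem P2]{El}, and tangent cones were studied by Bellettini \cite{Be}. For general calibrations the known regularity theory concerns \emph{integral} cycles. These are smooth outside a set of codimension two \cite{Alm,Sp}, which is rectifiable \cite{MPSS}. Theorem \ref{TB} shows that nothing of this kind holds for the rectifiable part of a real cycle. A question similar to (Q1) arises in Tian's compactness theory for instantons \cite{Ti}, where the bubbling locus is a calibrated rectifiable current and its sum with a diffuse Chern--Weil current is closed. By Theorem \ref{TA}, positivity and integer multiplicities do not suffice to show that such a locus is closed. We make no claim about instantons themselves.

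\section{The linear model}\label{S2}

We identify vectors and covectors by the metric. A $k$-form $R$ with integrable or distributional coefficients is thus a $k$-current, and
\[
\partial=d^*=-\sum_a\iota_{e_a}\nabla_{e_a}
\]
in any orthonormal frame. The letters $c$ and $C$ denote positive constants that may change from line to line. In Sections \ref{S2}--\ref{S5} the geometry is special.

Consider the constant form $\phi$ on $\R^{k+q}$. The group $G$ is transitive on the unit sphere and on the calibrated planes \cite{HL1}. Fix a calibrated plane $P$, with unit $k$-vector $\xi$, orthogonal complement $Q$ and stabilizer $H\subset G$. Let $\cC\subset\Lambda^k$ be the closed convex cone generated by the calibrated planes and let $E$ be its linear span. Interiors are taken in $E$. Put
\[
W=\mathfrak g\cdot\xi\subset E,\qquad \Lambda_{(2)}=\Lambda^{k-2}P\otimes\Lambda^2Q .
\]
Given a positive orthonormal basis $e_1,\dots,e_k$ of $P$ and an orthonormal basis $\nu_1,\dots,\nu_q$ of $Q$, and $I\subset\{1,\dots,m\}$, let $\xi_I$ be obtained from $\xi=e_1\wedge\dots\wedge e_k$ by replacing $e_i$ with $\nu_i$ for all $i\in I$. The following facts are checked in Appendix \ref{App}.

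\begin{lemma}\label{alg}
\begin{itemize}
\item[(a)] $\phi\in\Int\cC$.
\item[(b)] $H$ is transitive on the unit sphere of $Q$. The vectors of $E\cap\Lambda_{(2)}$ fixed by $H$ form a space of dimension at most one.
\item[(c)] The bases can be chosen as follows. Identify the span of $e_i,\nu_i$, $i\le m$, with $\C^m$ by $\nu_i=\sqrt{-1}\,e_i$. Then the product of any special Lagrangian plane of $\C^m$ with $e_{m+1}\wedge\dots\wedge e_k$ is calibrated. Moreover, modulo $\R\xi\oplus\Lambda_{(2)}$, the form $\phi$ is a combination of the $\xi_I$ with $|I|\ge4$ even.
\item[(d)] Let $F=E^\perp$. There is a subspace $F'\subset\Lambda^{k-1}$, which is zero or consists of the exterior multiples of one $G$-invariant form, such that for all $\zeta\ne0$
\[
\{w\in F:\zeta\wedge w=0\}=\zeta\wedge F' .
\]
\end{itemize}
\end{lemma}

The next lemma is the $2\times2$ inequality mentioned in the Introduction.

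\begin{lemma}\label{dom}
For $w\in W$ and $\lambda>0$ there is $e\in E$ with
\[
\lambda\xi+w+e\in\cC,\qquad |e|\le C|w|^2/\lambda .
\]
\end{lemma}

\begin{proof}
Write $w=X\xi$ with $X\in\mathfrak g$ and $|X|\le C|w|$. Apply Taylor's formula to $\lambda\exp(X/\lambda)\xi\in\cC$. The bound is uniform because $G$ acts by isometries.
\end{proof}

We now consider forms that depend only on $y\in Q$. On them $\partial$ reduces to
\[
\partial_Q=-\sum_j\iota_{\nu_j}\frac{\partial}{\partial y_j},
\]
which we understand in the sense of distributions on all of $Q$.

\begin{prop}\label{kappa}
For $v\in P$ there is a smooth map $\kappa_v:Q\setminus\{0\}\to W$, homogeneous of degree $1-q$, with
\[
\partial_Q\kappa_v=\delta_0\,\iota_v\xi .
\]
It is linear in $v$, and $H$-equivariant in $(v,y)$.
\end{prop}

\begin{proof}
For $b\in Q\setminus\{0\}$ and $X\in\mathfrak g$ we have $\iota_b(X\xi)=-\iota_{Xb}\xi$, since $\iota_b\xi=0$. As $G$ is transitive on the sphere, $\mathfrak g\cdot b=b^\perp\supset P$. Hence $\iota_b$ maps $W$ onto $\Lambda^{k-1}P$. Let $w(v,b)\in W$ be the solution of least norm of $\iota_bw=\iota_v\xi$. It is equivariant and linear in $v$. In $b$ it is smooth, odd and homogeneous of degree $-1$. The inverse Fourier transform of $\sqrt{-1}\,w(v,\cdot)$ is real and has the required properties.
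\end{proof}

The following is the step that has no analogue in complex geometry.

\begin{prop}\label{model}
Let $0<\beta<\gamma_0$. There is a smooth $H$-equivariant map
\[
S:Q\setminus\{0\}\to\Int\cC,
\]
homogeneous of degree $2-\beta-q$, with $\partial_QS=0$.
\end{prop}

\begin{proof}
Let $\cD$ be the closure of $\cC+\R\xi$. This is a convex cone with interior $\Int\cC+\R\xi$. For $t\in\R^m$ with $\sum t_i=0$, Lemma \ref{alg}(c) shows that
\[
\xi(t)=\bigwedge_{i\le m}(\cos t_i\,e_i+\sin t_i\,\nu_i)\wedge e_{m+1}\wedge\dots\wedge e_k
\]
is calibrated. Therefore $\cC$ contains
\begin{equation}\label{even}
\frac{\xi(t)+\xi(-t)}2=\sum_{|I|\text{ even}}\ \prod_{i\in I}\sin t_i\prod_{i\notin I}\cos t_i\ \xi_I .
\end{equation}

\noindent\textbf{Step 1:} \emph{if $s\in E\cap\Lambda_{(2)}$ is fixed by $H$ and $\langle\phi,s\rangle>0$, then $s\in\Int\cD$.}

Let $|I|\ge4$ be even. Choose $t$ small, with support exactly $I$ and sum zero. It may have either one or two negative entries, so the coefficient of $\xi_I$ in \eqref{even} can be given either sign. All other terms are indexed by proper subsets of $I$. Start from $\phi\in\Int\cC$, and add nonnegative multiples of such vectors in order of decreasing $|I|$. By Lemma \ref{alg}(c) we can reach in this way a point of $\Int\cC$ lying in $\R\xi\oplus\Lambda_{(2)}$. Its average over $H$ is a point $\lambda\xi+s_0\in\Int\cC$, where $s_0\in E\cap\Lambda_{(2)}$ is fixed by $H$. In particular $s_0\in\Int\cD$.

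The functional $\langle\phi-\xi,\cdot\rangle$ is nonnegative on $\cC$ and is not zero on $E$. It is thus positive at $\lambda\xi+s_0$, which means $\langle\phi,s_0\rangle>0$. By Lemma \ref{alg}(b), $s$ is a positive multiple of $s_0$.

\medskip
\noindent\textbf{Step 2:} \emph{a solution with values in $\cD$ for the exponent $\gamma_0$.}

The vector $\Xi=\sum_{i<j\le m}\xi_{\{i,j\}}$ is invariant under $SO(m)\subset SU(m)$. On the span $\R^m$ of $\nu_1,\dots,\nu_m$ let $u$ be a radial function with $u'(r)=-r^{3-m-\gamma_0}$, and put
\[
Z_0=\sum_{l,l'\le m}\frac{\partial^2u}{\partial y_l\partial y_{l'}}\ \iota_{\nu_l}(\nu_{l'}\wedge\Xi).
\]
The distributional Hessian of $u$ is locally integrable, being homogeneous of degree $2-m-\gamma_0>-m$. Since contractions anticommute, $\partial_QZ_0=0$.

At $y=\nu_1$ the Hessian is diagonal with entries $m+\gamma_0-3,-1,\dots,-1$. The coefficient of $\xi_{\{i,j\}}$ in $Z_0$ is the sum of the entries with index different from $i$ and $j$. Hence
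\[
Z_0(\nu_1)=-(m-2)\sum_{j>1}\xi_{\{1,j\}}+\gamma_0\sum_{1<i<j}\xi_{\{i,j\}}=\gamma_0\sum_{i<j}t_it_j\,\xi_{\{i,j\}},
\]
where $t=(m-1,-1,\dots,-1)$ and we used \eqref{gamma}. Apply \eqref{even} to $\eps t$, subtract the multiple of $\xi$, divide by $\eps^2$ and let $\eps\to0$. This gives $Z_0(\nu_1)\in\cD$. Since $\langle\phi,\xi_{\{i,j\}}\rangle=-1$, we also have $\langle\phi,Z_0(\nu_1)\rangle=\gamma_0|t|^2/2>0$. Rotating the bases by $SO(m)$ gives the same conclusions at every $y\neq0$.

Regard $Z_0$ as a vector-valued measure on $Q$. If $q>m$ it is carried by $\R^m$, and $\partial_QZ_0=0$ remains true because $\iota_{\nu_j}Z_0=0$ for $j>m$. Let $Z$ be its average over $H$. It is equivariant and homogeneous of degree $2-\gamma_0-q$, so by Lemma \ref{alg}(b) it is a locally integrable function, smooth outside the origin. It has values in $\cD\cap\Lambda_{(2)}$, and it satisfies $\partial_QZ=0$ and $\langle\phi,Z\rangle>0$.

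\medskip
\noindent\textbf{Step 3:} \emph{passing to the interior.}

Put
\[
Z_\beta(y)=\int_Q|y-y'|^{\gamma_0-\beta-q}\,Z(y')\,dy' .
\]
The integral converges absolutely for $y\ne0$, because $\beta<\gamma_0$ and $2-\beta<q$. The result is equivariant and homogeneous of degree $2-\beta-q$, and $\partial_QZ_\beta=0$. If $|y|=1$, the kernel is bounded below on $\{2<|y'|<3\}$. Hence
\[
Z_\beta(y)\in c\int_{2<|y'|<3}Z(y')\,dy'+\cD\subset\Int\cD
\]
by Step 1. For a large constant $\lambda$, the map $S=Z_\beta+\lambda|y|^{2-\beta-q}\xi$ therefore has values in $\Int\cC$. The added term is annihilated by $\partial_Q$.
\end{proof}

\section{Hodge theory and a right inverse for the boundary}\label{S3}

Let $(M,\phi)$ be closed and special. The spaces $E$, $F$, $F'$ and the cone $\cC$ define parallel bundles on $M$, which we denote by the same letters. Let $\bG$ be the Green operator of the Hodge Laplacian. If $f$ is a boundary, its Biot--Savart form $d\bG f$ solves $\partial R=f$. A positive current must have values in $E$, so we have to correct this solution.

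\begin{prop}\label{inverse}
There is a pseudodifferential operator $\cK$ of order $-1$, from $(k-1)$-forms to sections of $E$, such that
\[
\partial\cK\partial R=\partial R
\]
for every distributional section $R$ of $E$.
\end{prop}

\begin{proof}
Let $\Pi=1-d\bG\partial$ be the $L^2$-orthogonal projection of $k$-forms onto $\ker\partial$, and let $\pi$ be the pointwise projection onto $F$. By Lemma \ref{alg}(d), and since parallel forms are closed, $d$ restricts to an operator $A$ from sections of $F'$ to sections of $F$. We have $\Pi A=0$, and so $A^*\pi\Pi=0$. On sections of $F$ consider
\[
N=\pi\Pi+A(1+\nabla^*\nabla)^{-1}A^* .
\]
Both summands are self-adjoint, nonnegative and of order $0$. An element $w$ in the kernel of the principal symbol at $\zeta\neq0$ satisfies $\zeta\wedge w=0$ and is orthogonal to $\zeta\wedge F'$. It vanishes by Lemma \ref{alg}(d). Thus $N$ is elliptic, and its generalized inverse $N^{-1}$ is a pseudodifferential operator of order $0$. Define
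\[
\cK=(1-\pi)\big(1-\Pi N^{-1}\pi\big)\,d\bG .
\]

Let $R$ be a smooth section of $E$ and put $b=d\bG\partial R=R-\Pi R$. Then $\pi b=-\pi\Pi R$. This is orthogonal to $\ker N$, because $\ker N\subset\ker\Pi$. So $w=N^{-1}\pi b$ solves $Nw=\pi b$. Applying $A^*$ gives
\[
A^*A(1+\nabla^*\nabla)^{-1}A^*w=0,
\]
and hence $A(1+\nabla^*\nabla)^{-1}A^*w=0$. It follows that $\pi\Pi w=\pi b$. Therefore $\cK\partial R=b-\Pi w$, whose boundary is $\partial R$. The identity extends to distributions by continuity.
\end{proof}

Let $L$ be a compact calibrated submanifold and $r=\dist(\cdot,L)$. The kernel of an operator of order $-1$ is $O(\dist^{1-k-q})$, see \cite[Ch.~VI]{St}. In tubular coordinates $(x,y)$, integration of this bound over $x'\in\R^k$ gives $C|y-y'|^{1-q}$. For $0<s<q-1$ we have
\[
\int_{\R^q}|y-y'|^{1-q}|y'|^{s-q}\,dy'=C|y|^{s+1-q}.
\]
Since $q\ge3$, we conclude that for $0<s\le1$
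\begin{equation}\label{gain}
|f|\le r^{s-q}\quad\Longrightarrow\quad|\cK f|\le C_s\,r^{s+1-q}.
\end{equation}
Moreover $\cK f$ is smooth wherever $f$ is.

\section{Positive cycles around a calibrated submanifold}\label{S4}

We now transplant the linear model to a tubular neighborhood of $L$. Along $L$ choose local $G$-frames $e_1,\dots,e_k,\nu_1,\dots,\nu_q$ whose first $k$ vectors are a positive basis of $TL$. Two such frames differ by an element of $H$. We use the coordinates $(x,y)\mapsto\exp_x(\sum y_j\nu_j)$, in which $r=|y|$, and extend the frames by parallel transport along normal geodesics. Then $\xi$, $W$ and $S$ are globally defined in the tube, $\xi$ is a field of calibrated planes, and $[L]=\delta_0(y)\,\xi$. Functions on $L$ are extended independently of $y$. We fix a cutoff $\chi(r)$ supported in the tube and equal to $1$ near $L$.

At $y=0$ we have $\nu_j=\partial/\partial y_j$, and the $e_i$ are tangent to $L$. Hence, in these frames, $\partial-\partial_Q$ is a combination of $1$, $\partial/\partial x_i$ and $y_j\,\partial/\partial y_l$ with smooth matrix coefficients. Consequently, if $R$ is smooth outside $L$ and $s>0$,
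\begin{equation}\label{error}
|R|+|\nabla_xR|+r|\nabla_yR|\le r^{s-q}\quad\Longrightarrow\quad|\partial R-\partial_QR|\le Cr^{s-q}.
\end{equation}
This holds for the distributional derivatives, since the boundary terms on $\{r=\eps\}$ are $O(\eps^s)$.

For multiples of $\xi$ we need one more order.

\begin{lemma}\label{radial}
Let $\psi\in C^\infty(L)$, let $v$ be its gradient on $L$, and let $\rho(r)$ be locally integrable in the tube. Then
\[
\partial(\psi\rho\,\xi)=-\rho\,\iota_v\xi+O(r|\rho|),\qquad \partial(\psi[L])=-\delta_0\,\iota_v\xi .
\]
\end{lemma}

\begin{proof}
The second identity is Stokes' theorem on $L$. The vector $\nabla r$ is orthogonal to the plane $\xi$, so $\partial(\psi\rho\,\xi)=\rho\,\partial(\psi\xi)$ for smooth $\rho$, and by approximation for all $\rho$. It remains to see that the smooth form $\partial\xi$ vanishes along $L$. There the normal derivatives of $\xi$ are zero, and
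\[
\nabla_{e_i}\xi=\sum_j\mathrm{II}(e_i,e_j)\wedge\iota_{e_j}\xi .
\]
Hence $\partial\xi=\sum_{i,j}\mathrm{II}(e_i,e_j)\wedge\iota_{e_i}\iota_{e_j}\xi=0$, because the second fundamental form $\mathrm{II}$ is symmetric.
\end{proof}

The next proposition provides a positive cycle, of density zero everywhere, which will absorb all the terms that are not positive.

\begin{prop}\label{back}
Let $0<\alpha\le\beta<\gamma_0$ and $\sigma=(\beta-\alpha)/2$. There is a cycle $B$, given by a section of $E$ that is smooth outside $L$ and satisfies $|B|\le Cr^{\alpha-q}$, with the following property. At every point outside $L$,
\[
B+w+e\in\cC\qquad\text{if}\quad w\in W,\quad e\in E,\quad |w|\le r^{1-\sigma-q},\quad |e|\le r^{2-\sigma-q}.
\]
Outside the tube we take $w=0$.
\end{prop}

\begin{proof}
Let $S$ be as in Proposition \ref{model} and put $B_0=\chi\cdot(r^{\alpha-q}\xi+S)$. By \eqref{error} and Lemma \ref{radial},
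\[
|\partial B_0|\le C\big(r^{1+\alpha-q}+r^{2-\beta-q}\big)\le Cr^{1-q}.
\]
So $e_0=-\cK\partial B_0$ is $O(r^{2-q})$ by \eqref{gain}, and $B_0+e_0$ is a cycle by Proposition \ref{inverse}.

By homogeneity there is $c_0>0$ such that the ball of $E$ with center $S$ and radius $c_0r^{2-\beta-q}$ lies in $\cC$. Let $w,e$ be as in the statement and let $0<c<1$. Since $2\sigma+\alpha=\beta$, Lemma \ref{dom} gives $e'\in E$ with
\[
r^{\alpha-q}\xi+cw+e'\in\cC,\qquad|e'|\le Cc^2r^{2-\beta-q}.
\]
As $\sigma\le\beta$, we can fix $c$ and $r_1$ so small that on $\{r<r_1\}$ we have $\chi=1$ and $|e_0+ce-e'|<c_0r^{2-\beta-q}$. On this set
\[
B_0+e_0+cw+ce=(r^{\alpha-q}\xi+cw+e')+(S+e_0+ce-e')\in\cC .
\]
On $\{r\ge r_1\}$ the left-hand side is a bounded element of $E$. By Lemma \ref{alg}(a), it lies in $\cC$ after we add $\lambda\phi$ with $\lambda$ a large constant. Since $\partial\phi=0$, we may take $B=c^{-1}(B_0+e_0+\lambda\phi)$.
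\end{proof}

For $\psi\in C^\infty(L)$ with gradient $v$, let
\begin{equation}\label{V}
V_\psi=\psi[L]+\chi\kappa_v .
\end{equation}
This is globally defined, by the equivariance of $\kappa$. The singular parts of its boundary cancel by Proposition \ref{kappa} and Lemma \ref{radial}. By \eqref{error}, what remains is a form that is smooth outside $L$, with $|\partial V_\psi|\le Cr^{1-q}$.

\begin{proof}[Proof of Theorem \ref{TC}(ii)]
Apply Proposition \ref{back} with $\alpha=\beta=\gamma$, so that $\sigma=0$, and put
\[
T=V_\theta-\cK\partial V_\theta+\lambda B .
\]
This is a cycle. The term $\chi\kappa_v$ has values in $W$ and is $O(r^{1-q})$, while $\cK\partial V_\theta$ has values in $E$ and is $O(r^{2-q})$. Hence $T-\theta[L]$ is positive for large $\lambda$. It is smooth outside $L$ and bounded by $Cr^{\gamma-q}$, which gives the mass estimate.
\end{proof}

To reach discontinuous densities we use this construction infinitely many times, and so we need a version of it whose cost is small. Let $\rho_\eps(y)=\eps^{-q}\rho(y/\eps)$, where $\rho\ge0$ is a smooth radial function of integral $1$ supported in the unit ball of $Q$.

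\begin{prop}\label{move}
Let $0<\alpha<\gamma_0$, $\psi\in C^\infty(L)$ and $\delta>0$. For every small enough $\eps$ there is a positive form $D$ with $|D|\le\delta\,r^{\alpha-q}$ such that
\[
\psi\rho_\eps\,\xi-\psi[L]+D
\]
is a cycle.
\end{prop}

\begin{proof}
Fix $\beta\in(\alpha,\gamma_0)$, and let $\sigma>0$ and $B$ be as in Proposition \ref{back}. With convolution in the variable $y$, put
\[
w=\chi\cdot(\rho_\eps*\kappa_v-\kappa_v),\qquad U=\psi\rho_\eps\,\xi-\psi[L]+w .
\]
The form $w$ has values in $W$. We estimate its two terms separately when $r\le2\eps$, and use the mean value theorem when $r>2\eps$. This gives
\[
|w|+|\nabla_xw|+r|\nabla_yw|\le Cr^{1-q}\min\{1,\eps/r\}\le C\eps^\sigma r^{1-\sigma-q}.
\]
For small $\eps$ we have $\partial_Qw=(\rho_\eps-\delta_0)\iota_v\xi+O(\eps)$, where the last term comes from $d\chi$. Also $r\rho_\eps\le C\eps^\sigma r^{1-\sigma-q}$. Then \eqref{error}, Lemma \ref{radial} and \eqref{gain} yield
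\[
|\partial U|\le C\eps^\sigma r^{1-\sigma-q},\qquad|\cK\partial U|\le C\eps^\sigma r^{2-\sigma-q}.
\]
By Proposition \ref{back}, the form $D=w-\cK\partial U+\lambda\eps^\sigma B$ is positive for a constant $\lambda$ independent of $\eps$. It satisfies $|D|\le C\eps^\sigma r^{\alpha-q}$. The current in the statement equals $U-\cK\partial U+\lambda\eps^\sigma B$, which is a cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
The function $\theta$ is bounded and upper semicontinuous. It is therefore the pointwise limit of a decreasing sequence of smooth functions $\theta_0\ge\theta_1\ge\cdots$, with $\theta_0$ constant. Put $\psi_j=\theta_{j-1}-\theta_j\ge0$ and fix $\alpha\in(0,\gamma_0)$. Apply Proposition \ref{move} to $\psi_j$ with $\delta=2^{-j}$, choosing $\eps_j\to0$. This gives positive cycles
\[
T_j=\theta_j[L]+\sum_{i\le j}\big(\psi_i\rho_{\eps_i}\xi+D_i\big).
\]
Since $\sum\psi_i\le\theta_0$ and $\sum|D_i|\le r^{\alpha-q}$, they converge in mass to a positive cycle
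\[
T=\theta[L]+\sum_{i\ge1}\big(\psi_i\rho_{\eps_i}\xi+D_i\big)=\theta[L]+R,
\]
with $R$ integrable. Outside $L$ the form $R$ is locally bounded, so the density vanishes there.

Let $p\in L$. We have $\Theta(T_j,p)\ge\theta_j(p)\ge\theta(p)$. By \eqref{mono},
\[
e^{Cs}\|T_j\|(B_s(p))\ge\theta(p)\,\omega_ks^k
\]
for small $s$, uniformly in $j$. Letting $j\to\infty$ and then $s\to0$ gives $\Theta(T,p)\ge\theta(p)$.

For the opposite inequality fix $j$. The forms $\psi_i\rho_{\eps_i}\xi$ with $i\le j$ are bounded, and $\sum D_i$ has mass $O(s^{k+\alpha})$ in $B_s(p)$. These terms do not contribute to the density. The remaining terms have integral $\theta+\sum_{i>j}\psi_i=\theta_j$ over each normal fiber, with respect to $dy$. As $s\to0$, the volume element on $B_s(p)$ is $(1+o(1))$ times the product volume, and $B_s(p)$ projects into a ball of $L$ of radius $(1+o(1))s$. Hence $\Theta(T,p)\le\theta_j(p)$. Now let $j\to\infty$.
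\end{proof}

\section{The case of flat tori}\label{S5}

Let $M=\bT^k\times\bT^q$, where $\bT=\R/\mathbb Z$, with a constant special calibration for which $L=\bT^k\times\{0\}$ is calibrated. Here mass can be moved from $L$ to a nearby parallel torus without being spread out.

\begin{prop}\label{jump}
Let $\psi\in C^\infty(\bT^k)$ and $\delta>0$. For every small enough $z\in\R^q$ there is a positive form $D$ with $\|D\|_{L^1}\le\delta$ such that $\psi[L+z]-\psi[L]+D$ is a cycle.
\end{prop}

\begin{proof}
A superscript $z$ denotes translation by $z$. Fix $0<\alpha<\beta<\gamma_0$, with $\sigma$ and $B$ as in Proposition \ref{back}, and let $V=V_\psi$ be given by \eqref{V}. Both $f=\chi\kappa_v$ and $f=\partial V$ satisfy $|f|+r|\nabla f|\le Cr^{1-q}$. Hence
\[
|f^z-f|\le C|z|^\sigma\big(r^{1-\sigma-q}+(r^z)^{1-\sigma-q}\big).
\]
Put $w=(\chi\kappa_v)^z-\chi\kappa_v$ and $e=-\cK\partial(V^z-V)$. The estimate \eqref{gain}, applied to $L$ and to $L+z$, gives
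\[
|e|\le C|z|^\sigma\big(r^{2-\sigma-q}+(r^z)^{2-\sigma-q}\big).
\]
At each point use Proposition \ref{back} for the nearer of the two tori. It shows that
\[
D=w+e+\lambda|z|^\sigma(B+B^z)
\]
is positive for a constant $\lambda$ independent of $z$. Its $L^1$ norm is $O(|z|^\sigma)$, and $V^z-V+e$ is a cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
Let $b_j(x)$ be the $j$-th binary digit of the first coordinate $x_1$ of $x\in\bT^k$. Choose smooth functions $\chi_j:\bT^k\to[0,1]$ that agree with $b_j$ outside open sets $O_j$ of measure at most $2^{-j-1}$. For $a\in\{0,1\}^j$ put
\[
\psi_a=\prod_{i\le j}\chi_i^{a_i}(1-\chi_i)^{1-a_i}.
\]

\noindent\textbf{Step 1:} \emph{the cycle.}

Starting from $T_0=[L]$, we construct vectors $z_j=t_j\nu_1$ and positive cycles
\[
T_j=\sum_{a\in\{0,1\}^j}\psi_a\Big[L+\sum_{i\le j}a_iz_i\Big]+\sum_{i\le j}D_i ,
\]
where $D_i$ is positive and $\|D_i\|_{L^1}\le2^{-i}$. To pass from $T_{j-1}$ to $T_j$, apply Proposition \ref{jump} to the function $\chi_j\psi_a$ on each of the $2^{j-1}$ tori, with a common small vector $z_j$. We also require $0<t_j<t_{j-1}/3$, with $t_0=1$. Then the map $a\mapsto\sum a_jz_j$ from $\{0,1\}^{\mathbb N}$ to $\bT^q$ is injective.

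Let $\mu_x$ be the law of $\sum a_jz_j$ when the $a_j$ are independent and equal to $1$ with probability $\chi_j(x)$. The cycles $T_j$ converge weakly to the positive cycle
\[
T=\xi\,\mu_x(dy)\,dx+\sum_{i\ge1}D_i .
\]

\noindent\textbf{Step 2:} \emph{the set $E_1(T)$ has positive measure.}

If $x\notin\bigcup O_j$, then $T_j$ has density at least $1$ at the point $\big(x,\sum_{i\le j}b_i(x)z_i\big)$. These points converge, and by \eqref{mono} their limit lies in $E_1(T)$. So the projection of $E_1(T)$ to $\bT^k$ has measure at least $1/2$, and $\cH^k(E_1(T))\ge1/2$.

\medskip
\noindent\textbf{Step 3:} \emph{analytic submanifolds carry no mass.}

Almost every $x$ lies in only finitely many $O_j$. For such $x$, the measure $\mu_x$ is carried by points $\sum a_jz_j$ with $a_j=b_j(x)$ for all large $j$. A given $y$ is of this form for at most countably many values of $x_1$. Hence $\|T\|(L+y)=0$ for every $y$.

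Now let $Z$ be a connected real analytic $k$-dimensional submanifold that is not contained in any $L+y$. Then the set $Z'$ of points where $Z$ is tangent to $P$ is $\cH^k$-null. By \eqref{mono}, $\|T\|$ vanishes on $\cH^k$-null sets, so $\|T\|(Z')=0$. Let $g$ be a locally defined smooth function that vanishes on $Z$, and let $h_\eps(g)=\eps\arctan(g/\eps)$. In the identity
\[
\partial\big(h_\eps(g)T\big)=-h_\eps'(g)\,\iota_{\nabla g}T
\]
the left-hand side tends to $0$ with $\eps$. Hence $\mathbf 1_{\{g=0\}}\,\iota_{\nabla g}T=0$. On $Z$ the polar vector of $T$ is $\xi$, since $\sum D_i$ is integrable. Letting $g$ run over local defining functions, we see that $\mathbf 1_Z\|T\|$ is carried by $Z'$. Thus $\|T\|(Z)=0$.

Calibrated submanifolds of a flat torus are minimal, hence real analytic. The last assertion of the theorem follows because $\|T\|\ge\cH^k$ on $E_1(T)$.
\end{proof}

\section{The critical exponent}\label{S6}

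In this section $\phi$ is an arbitrary parallel calibration. We first show that a calibrated plane cannot tilt away from another one in a single direction.

\begin{lemma}\label{angle}
Let $\xi$ and $\eta$ be calibrated planes at a point, and let $Q$ be the orthogonal complement of $\xi$. Let $\tau^2$ be the trace on $\eta$ of the orthogonal projection onto $Q$. For every unit vector $\nu\in Q$, its projection $\nu^\eta$ onto $\eta$ satisfies
\[
(2-\gamma_0)\,|\nu^\eta|^2\le\tau^2 .
\]
\end{lemma}

\begin{proof}
By the singular value decomposition, there are positive orthonormal bases $e_i$ of $\xi$ and $e_i'=\cos t_i\,e_i+\sin t_i\,f_i$ of $\eta$, with $t_i\in[0,\pi]$ and unit vectors $f_i\in Q$. Those $f_i$ for which $\sin t_i\ne0$ are orthogonal, so there are at most $m$ of them. We may assume that $\sin t_1$ is the largest sine. Then $|\nu^\eta|\le\sin t_1$ and $\tau^2=\sum\sin^2t_i$.

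The linear form $\phi(\cdot,e_2',\dots,e_k')$ has norm at most $1$ and takes the value $1$ at $e_1'$, so it equals $\langle\cdot,e_1'\rangle$. Likewise $\phi(\cdot,e_2,\dots,e_k)=\langle\cdot,e_1\rangle$. Expanding $e_2',\dots,e_k'$ one at a time gives
\[
\sin t_1=\phi(f_1,e_2',\dots,e_k')\le|\phi(f_1,e_2,\dots,e_k)|+\sum_{i\ge2}\sin t_i=\sum_{i\ge2}\sin t_i .
\]
By Cauchy--Schwarz, $\sin^2t_1\le(m-1)(\tau^2-\sin^2t_1)$. It remains to note that $2-\gamma_0=m/(m-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TC}(i)]
Write the polar vector of $T$ measurably as an average of calibrated planes $\eta$. This gives a measure $\mathcal V$ on the bundle of calibrated planes which projects to $\|T\|$. For a $C^1$ vector field $X$ and a calibrated plane $\eta$ one has $(\mathcal L_X\phi)(\eta)=\diver_\eta X$, see \cite{HL1}. Hence
\begin{equation}\label{stat}
\int\diver_\eta X\,d\mathcal V=T(d\iota_X\phi)=0 .
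\end{equation}

In a tube around $L$ let $\xi$ be the parallel transport of $TL$ along normal geodesics. It is calibrated, and $\nabla r$ lies in its orthogonal complement $Q$. The Hessian of $r^2/2$ is the projection onto $Q$, minus the form $r\langle\mathrm{II},\nabla r\rangle$ on $\xi$, plus $O(r^2)$. The form $\langle\mathrm{II},\nabla r\rangle$ has trace zero on $\xi$ because $L$ is minimal, so its trace on $\eta$ is $O(\tau^2)$. Write $\nabla^\eta r$ for the projection of $\nabla r$ onto $\eta$. By Lemma \ref{angle}, in a small tube
\[
\tr_\eta\nabla^2(r^2/2)\ge(1-Cr)\tau^2-Cr^2\ge(2-\gamma_0-C_1r)|\nabla^\eta r|^2-Cr^2 .
\]
For $h>0$ let $g(r)=e^{C_1r}(r^2+h^2)^{(\gamma_0-2)/2}$. Then $r^2g\le C$, and
\begin{align*}
\diver_\eta(g\,r\nabla r)&=g\,\tr_\eta\nabla^2(r^2/2)+rg'\,|\nabla^\eta r|^2\\
&\ge(2-\gamma_0)\frac{h^2g}{r^2+h^2}\,|\nabla^\eta r|^2-C .
\end{align*}
Use $X=\chi g\,r\nabla r$ in \eqref{stat}, where $\chi\ge0$ is a fixed cutoff equal to $1$ near $L$. The term containing $d\chi$ is bounded independently of $h$. We get
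\begin{equation}\label{tilt}
\int_{\{0<r<h\}}|\nabla^\eta r|^2\,d\mathcal V\le Ch^{2-\gamma_0}.
\end{equation}

Let $\chi_h(r)$ be equal to $1$ for $r\le h/2$ and to $0$ for $r\ge h$, with $|\chi_h'|\le4/h$. For a smooth $(k-1)$-form $\varphi$, Cauchy--Schwarz and \eqref{tilt} give
\begin{align*}
|T(\chi_h\,d\varphi)|=|T(d\chi_h\wedge\varphi)|&\le\frac Ch\int_{\{0<r<h\}}|\nabla^\eta r|\,d\mathcal V\\
&\le C\Big(h^{-\gamma_0}\|T\|(\{0<r<h\})\Big)^{1/2}.
\end{align*}
As $h\to0$ the left-hand side tends to $|(\mathbf 1_LT)(d\varphi)|$. By \eqref{decay}, $\mathbf 1_LT$ is a cycle. It has finite mass and is supported in $L$, so the constancy theorem \cite[4.1.31]{Fe} finishes the proof.
\end{proof}

\appendix
\section{Linear algebra of the special calibrations}\label{App}

We prove Lemma \ref{alg}. We use the normal forms and stabilizers given in \cite{HL1}, and the irreducible decompositions of forms given in \cite[Ch.~10]{Jo}. We write $\omega$ and $\Omega$ for the K\"ahler form and the complex volume form, and $\varphi$ for the associative form.

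\subsection{The span of the calibrated planes}
The spaces $F=E^\perp$ and $F'$ are as follows.
\[
\begin{array}{l|c|c}
 & F & F'\\ \hline
\text{special Lagrangian} & \omega\wedge\Lambda^{n-2}\oplus\R\Imag\Omega & \omega\wedge\Lambda^{n-3}\\
\text{associative} & \Lambda^3_7=\{\iota_v{*\varphi}\} & 0\\
\text{coassociative} & \Lambda^4_7=\Lambda^1\wedge\varphi & \R\varphi\\
\text{Cayley} & \Lambda^4_7 & 0
\end{array}
\]
The listed forms vanish on calibrated planes. In the last three rows this holds because they make up $\mathfrak{so}(k+q)\cdot\phi$, and $\phi$ attains its maximum at calibrated planes. It remains to see that the $G$-module $E$ generated by $\xi$ contains all the other summands.

For $SU(n)$, the spaces of primitive $(p,n-p)$-forms with $0<p<n$ are irreducible, nontrivial and pairwise inequivalent. The form $\xi=2^{-n}\bigwedge(dz_j+d\bar z_j)$ has a nonzero component in each of them, and along $\Real\Omega$. For $G_2$ the other summands have dimensions $1$ and $27$, and $\xi$ is neither orthogonal nor parallel to $\phi$. For $Spin(7)$ they have dimensions $1$, $27$ and $35$, the last one being the anti-self-dual forms. The components of $\xi$ in them have squared norms $\frac1{14}$, $\frac12-\frac1{14}$ and $\frac12$.

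In every case the only $G$-invariant vectors of $E$ are the multiples of $\phi$. The average of the calibrated planes over $G$ lies in $\Int\cC$ and has inner product $1$ with $\phi$. This proves (a).

\subsection{The stabilizer}
In the special Lagrangian case $H=SO(n)$ and $P\cong Q\cong\R^n$. In the two $G_2$ cases $H=SO(4)$, and $P$, $Q$ are $\R^4$ and $\Lambda^2_+\R^4$ in some order. In the Cayley case $H=Sp(1)^3/\{\pm1\}$, acting on $P$ through the first two factors and on $Q$ through the last two. So $H$ is always transitive on the unit sphere of $Q$.

The fixed vectors of $\Lambda_{(2)}$ correspond to equivariant maps $\Lambda^2P\to\Lambda^2Q$. These two modules have exactly one common irreducible summand, which is of real type, except in the special Lagrangian case with $n=4$. There the fixed space has dimension two, and it contains $\omega^2$, which is orthogonal to $E$. This proves (b).

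\subsection{Special Lagrangian subspaces}
On $\R\oplus\C^3$ and on $\C^4$, the three exceptional calibrations are
\[
dt\wedge\omega+\Real\Omega,\qquad \tfrac12\omega^2-dt\wedge\Imag\Omega,\qquad\tfrac12\omega^2+\Real\Omega .
\]
This gives the first assertion of (c), after a change of the phase of $\Omega$ in the coassociative case. As for the second, $\Real\Omega=\sum_{|I|\text{ even}}(-1)^{|I|/2}\xi_I$. The associative and coassociative forms lie in $\xi+\Lambda_{(2)}$, and the Cayley form lies in $\xi+\Lambda_{(2)}+\R\,\xi_{\{1,2,3,4\}}$.

\subsection{Exactness}
Clearly $\zeta\wedge F'\subset F$. Let $w\in F$ satisfy $\zeta\wedge w=0$, which means that $w$ vanishes on the hyperplane $\zeta^\perp$.

In the special Lagrangian case write $w=\omega\wedge w'+\lambda\Imag\Omega$. The hyperplane $\zeta^\perp\cong\R\oplus\C^{n-1}$ contains Lagrangian planes of every phase, so $\lambda=0$. On $\C^{n-1}$, multiplication by $\omega$ is injective in degrees at most $n-2$. Hence $w'$ vanishes on $\zeta^\perp$, and $w\in\zeta\wedge F'$.

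In the associative case, a nonzero $\iota_v{*\varphi}$ is a multiple of the form $\Imag\Omega$ of $v^\perp\cong\C^3$, which is not divisible by any $1$-form. So $w=0$. In the coassociative case $w=w'\wedge\varphi$, and multiplication by $\varphi$ is injective on $2$-forms. So $w'$ is a multiple of $\zeta$. In the Cayley case $w$ is self-dual, so $\zeta\wedge w=0$ implies $\iota_\zeta w=0$, and $w=0$. This proves (d).\qed

\end{document}
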